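\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ind}{{\rm ind}}
\newcommand{\nulli}{{\rm null}}
\newtheorem*{theorem}{Theorem}
\newtheorem{pro}{Proposition}
\newtheorem{lem}{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}{Definition}
\newtheorem{rem}{Remark}
\title{The second prime action on dynamically convex hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We prove that a dynamically convex hypersurface in $\R^{2n}$ either carries two prime closed characteristics of different action, or all its characteristics are closed. No pinching is assumed, and the closed characteristics may be degenerate and non-isolated.
\end{abstract}

\section{Introduction}

A smooth compact hypersurface $\Sigma\subset\R^{2n}$ transverse to the rays from the origin carries a Reeb flow. Its periodic orbits are the \emph{closed characteristics}, and their period is also called their \emph{action}. One calls $\Sigma$ \emph{Zoll} if all orbits are closed and have the same minimal period, as on the round sphere. It is natural to ask whether the closed orbits alone detect this property: if all prime closed characteristics have the same action, must $\Sigma$ be Zoll?

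In dimension three the answer is yes. Using embedded contact homology, Cristofaro-Gardiner and Mazzucchelli \cite{CM} show that a Reeb flow on a closed connected three-manifold is periodic as soon as its closed orbits have a common period, and they ask what happens in higher dimensions. A related theorem for simple closed geodesics on the two-sphere is due to Mazzucchelli and Suhr \cite{MS}.

For $n\ge3$ we know of two special cases. Ginzburg, G\"urel and Mazzucchelli \cite{GGM} prove that a convex hypersurface is Zoll if and only if its first $n$ Ekeland--Hofer spectral invariants coincide. If it lies between two concentric spheres whose radii have ratio less than $\sqrt2$, these invariants are smaller than twice the least action, as in the theorem of Ekeland and Lasry \cite{EL}, and a positive answer follows. Without pinching the $n$-th invariant can be an arbitrarily large multiple of the first.

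The other case is that of isolated orbits. It goes back to the proof by Ekeland and Hofer \cite{EH} that a convex hypersurface has two closed characteristics. Their bound was raised to $[n/2]+1$ by Long and Zhu \cite{LZ} and to $n$ by \c{C}ineli, Ginzburg and G\"urel \cite{CGG1}. The last paper allows dynamically convex hypersurfaces and shows that the homologically visible orbits have distinct actions if there are finitely many prime ones; see also \cite{CGG2}. In our question, however, the closed orbits form a compact set about which nothing is known in advance, and the Floquet multipliers may vary along it.

To our knowledge the question has remained open for convex hypersurfaces in every dimension $2n-1\ge5$. We answer it for all of them that have positive curvature:

\begin{theorem}
Let $\Sigma\subset\R^{2n}$, $n\ge2$, be a smooth compact star-shaped hypersurface which is dynamically convex, for example a convex hypersurface of positive Gauss curvature. Then either $\Sigma$ carries \emph{two} prime closed characteristics of different action, or $\Sigma$ is Zoll.
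\end{theorem}

The proof adapts the indirect argument by which Rademacher \cite{Ra} obtains a second closed geodesic on bumpy Finsler spheres. If there is only one geodesic, then its iterates must produce all the homology, so that the index rises by at most $2$ from one iterate to the next. The iteration theory of the index shows that it rises faster. Here we replace the single orbit by the compact family of all prime orbits, and the number $2$ by $2m$. Proposition~\ref{pro:jump} shows that, if the iterates produce $m$ new classes per step, then the power $e^{m-1}$ of the Euler class of the family is non-zero on the orbits of average index at most $2m$. Proposition~\ref{pro:euler} shows that it vanishes there unless $\Sigma$ is Zoll. The reason is that the average index bounds the nullity, so a minimal set carrying $e^{m-1}$ has to be a closed manifold. For $m=1$ this comparison is the one in \cite{EH}, and for $m=n$ the last step is the top-degree argument used in \cite{GGM}.

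\section{Critical Point Theory}

We identify $\R^{2n}$ with $\C^n$ and put $\lambda_z=\frac12\langle iz,\cdot\rangle$ and $\omega=d\lambda$. Let $H$ be the positively $2$-homogeneous function with $H^{-1}(1)=\Sigma$. It is smooth away from the origin, its gradient has a global Lipschitz constant $L$, and
\[
b_1|z|^2\le H(z)\le b_2|z|^2
\]
with constants $0<b_1\le b_2\le L$. The flow $\phi^s$ of the vector field $R=i\nabla H$ preserves $H$ and $\lambda$ and commutes with dilations. On $\Sigma$ we have $\lambda(R)=1$, and $\phi^s$ is the Reeb flow.

A closed characteristic $c$ of action $t$ is an orbit $c(s)=\phi^s(x)$, $0\le s\le t$, with $x\in\Sigma$ and $\phi^t(x)=x$. It is \emph{prime} if $t$ is the minimal period, and $c^j$ denotes its $j$-fold cover. The \emph{index} $\ind(c)$ is the Maslov-type index \cite[Ch.~5]{Lo} of the symplectic path $d\phi^s(x)$, $0\le s\le t$, that is, the lower semicontinuous extension of the Conley--Zehnder index. We put
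\[
P_c=d\phi^t(x),\qquad F_c=\ker(P_c-{\rm Id}),\qquad \nulli(c)=\dim F_c .
\]
The space $\R^{2n}$ is the $\omega$-orthogonal sum of the symplectic plane spanned by $x$ and $R(x)$ and of $\xi_x=T_x\Sigma\cap\ker\lambda$. On this plane $P_c$ is the identity, and on $\xi_x$ it is the linearized Poincar\'e map. Hence
\begin{equation}\label{eq:F}
F_c=\R x\oplus\R R(x)\oplus F'_c,\qquad F'_c=F_c\cap\xi_x .
\end{equation}
We call $\Sigma$ \emph{dynamically convex} if $\ind(c)\ge n$ for all $c$. The index computed on $\xi$ is larger by one, so this is the usual condition. It holds for convex hypersurfaces of positive Gauss curvature, cf.\ \cite{HWZ}, \cite[Ch.~15]{Lo}.

\emph{From now on we assume that all prime closed characteristics have the same action.} After a dilation this action is $1$. Then the flow defines a free action of $S^1=\R/\Z$ on the compact set
\[
K=\{x\in\Sigma\,;\ \phi^1(x)=x\}.
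\]
We write $c_x$ for the prime closed characteristic starting at $x\in K$, and $[x]$ for its class in $B=K/S^1$. Let $e\in H^2(B)$ be the Euler class of the circle bundle $K\to B$. Throughout we use Alexander--Spanier (\v{C}ech) cohomology with real coefficients. It is continuous under decreasing intersections of compact sets. Borel cohomology $H^*_{S^1}$ is a module over $H^*(BS^1)=\R[u]$, $\deg u=2$.

We use the saddle point reduction of Amann and Zehnder \cite{AZ} and, as Givental does \cite{Gi}, we restrict the resulting homogeneous function to a sphere. On loops $z\in H^1(S^1,\C^n)$ let $A=-i\,d/d\theta$ and
\[
\Phi_t(z)=\tfrac12\langle Az,z\rangle_{L^2}-t\int_0^1H(z)\,d\theta .
\]
This functional is invariant under the rotation $z\mapsto s.z=z(\cdot+s)$, and its critical points are the solutions of $\dot z=tR(z)$. On $E_k=\C^ne^{2\pi ik\theta}$ the operator $A$ is multiplication by $2\pi k$. Fix $T>1$ and an integer $N$ with $\pi N>TL+1$, and put
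\[
V_-=\bigoplus_{k=-N}^{0}E_k,\quad V_+=\bigoplus_{k=1}^{N}E_k,\quad V=V_-\oplus V_+,\quad D=\dim_\R V_-=2n(N+1).
\]
Let $S$ be the $L^2$-unit sphere in $V$. For $0\le\ell\le N$ let $S_\ell=S\cap\bigoplus_{k=-N}^{\ell}E_k$.

\begin{pro}\label{pro:reduction}
There is a continuous $S^1$-invariant function $\tau:S\to[0,T]$, of class $C^1$ on $\{0<\tau<T\}$, with the following properties.
\begin{itemize}
\item[(a)] The critical values in $(0,T)$ are integers. The set $K_j$ of critical points with value $j$ is the image of an embedding $g_j:K\to S$ with $g_j(\phi^{js}(x))=s.g_j(x)$. The function $\tau$ is smooth near $K_j$, and its Morse index at $g_j(x)$ is $D-n+\ind(c_x^j)$.
\item[(b)] For $0<t<T$ the sublevel set $X^t=\{\tau\le t\}$ contains $S_\ell$ if $0\le\ell\le b_1t/\pi$. It is disjoint from $V_+$ if $t<\pi/b_2$.
\end{itemize}
\end{pro}

\begin{proof}
Let $\Pi$ be the $L^2$-projection onto $V^\perp$. For $t\in[0,T]$ and $v\in V$ the equation
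\[
w=tA^{-1}\Pi\,\nabla H(v+w)
\]
has a unique solution $w=w(t,v)\in V^\perp$, because the right hand side is a contraction in $L^2$. By the equation, $w$ is a locally Lipschitz map into $H^1$. It is equivariant and $1$-homogeneous in $v$. The derivative of $\Phi_t$ at $v+w$ vanishes on $V^\perp$. Therefore $\varphi_t(v)=\Phi_t(v+w(t,v))$ is $C^1$ in $(t,v)$, invariant and $2$-homogeneous in $v$, and
\[
\partial_t\varphi_t(v)=-\int_0^1H(v+w)\,d\theta<0\qquad\text{for }v\ne0 .
\]
The critical points of $\varphi_t$ correspond to those of $\Phi_t$ by $v\mapsto v+w$. By the implicit function theorem in $H^1$, the function $\varphi$ is smooth wherever the loop $v+w$ avoids the origin.

For $v\in S$ let $\tau(v)$ be the least $t\in[0,T]$ with $\varphi_t(v)\le0$, and $\tau(v)=T$ if there is none. On $\{0<\tau<T\}$ it is the $C^1$ solution of $\varphi_{\tau(v)}(v)=0$.

(a) By Euler's identity, $v$ is a critical point of $\tau$ with value $t$ if and only if $d\varphi_t(v)=0$. This means that $v+w$ is a positive multiple of a loop $\theta\mapsto\phi^{t\theta}(x)$ with $x\in\Sigma$. By our assumption $t$ is then an integer $j$ and $x\in K$. We define $g_j(x)$ as the normalized projection of this loop to $V$. The loop can be recovered from its projection, so $g_j$ is injective. At $v=g_j(x)$ the Hessian of $\tau$ is a positive multiple of the restriction of $d^2\varphi_j(v)$ to $T_vS$. By homogeneity $v$ lies in the kernel of $d^2\varphi_j(v)$, so both forms have the same index. The index formula for the saddle point reduction \cite[Thm.~6.1.1]{Lo} says that this index is $\frac12\dim_\R V+\ind(c_x^j)$. Finally $\frac12\dim_\R V=D-n$.

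(b) Write $w=w_++w_-$, where $w_+$ contains the modes $k>N$ and $w_-$ the modes $k<-N$. The functional $\Phi_t$ is convex in the former modes and concave in the latter. Hence
\[
\Phi_t(v+w_+)\le\varphi_t(v)\le\Phi_t(v+w_-).
\]
For $v\in S_\ell$ the right hand side is at most $\pi\ell-tb_1$. For $v\in S\cap V_+$ the left hand side is at least $(\pi-tb_2)\|v+w_+\|_{L^2}^2$.
\end{proof}

Let $\sigma\in H^D_{S^1}(S,S\setminus V_+)$ be the pull-back of the equivariant Thom class of $V_-$ under the projection $S\to V_-$. Fix $0<t_0<\min\{1/2,\pi/b_2\}$. By Proposition~\ref{pro:reduction}(b) we can restrict $\sigma$ to the pairs $(X^t,X^{t_0})$. The next definition is a relative version of the index of Fadell and Rabinowitz \cite{FR}.

\begin{dfn}
For an integer $j\ge0$ with $j+\frac12<T$ put $X_j=X^{j+1/2}$. We denote by $k_j$ the least integer $k\ge0$ for which $u^k\sigma=0$ in $H^*_{S^1}(X_j,X^{t_0})$.
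\end{dfn}

\begin{lem}\label{lem:growth}
The numbers $k_j$ are finite, $k_0=0$, and $k_j\ge n\lfloor b_1j/\pi\rfloor$.
\end{lem}

\begin{proof}
For $1\le\ell\le N$ the sphere $S_0$ is an equivariant deformation retract of $S_\ell\setminus V_+$. So the Thom isomorphism identifies $u^k\sigma\in H^*_{S^1}(S_\ell,S_0)$ with
\[
u^k\in H^*_{S^1}(S_\ell\cap V_+)=\R[u]/(u^{n\ell}).
\]
The case $\ell=N$ gives $k_j\le nN$. For $\ell=\lfloor b_1j/\pi\rfloor$ we have $(S_\ell,S_0)\subset(X_j,X^{t_0})$, which gives the lower bound. Since $[t_0,1/2]$ contains no critical value, $k_0=0$.
\end{proof}

The Lusternik--Schnirelmann argument bounds $k_j-k_{j-1}$ by the order of nilpotency of $e$ on $B$. We need to know that orbits of large index can be left out. This is in the spirit of the index estimates for minimax points in \cite{LS} and \cite{Vi}.

\begin{pro}\label{pro:jump}
Let $j\ge1$ and $r\ge0$ be integers with $j+\frac12<T$. Let $B'\subset B$ be a compact set on which $e^r$ vanishes, and assume that
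\begin{equation}\label{eq:large}
\ind(c_x^j)>2k_{j-1}+2r+n\qquad\text{for all }[x]\in B\setminus B'.
\end{equation}
Then $k_j\le k_{j-1}+r$.
\end{pro}

\begin{proof}
Put $l=D+2k_{j-1}$. By the exact sequence of the triple $(X_j,X_{j-1},X^{t_0})$, the class $u^{k_{j-1}}\sigma$ is the image of some $\eta\in H^l_{S^1}(X_j,X_{j-1})$. It suffices to show that $u^r\eta=0$.

Let $K'=\{g_j(x)\,;\,[x]\in B'\}$. By \eqref{eq:large} and Proposition~\ref{pro:reduction}(a), all points of $K_j\setminus K'$ have Morse index greater than $l+2r$. The pull-back of $e$ to $H^2_{S^1}(K_j)$ is $\pm ju$, so $u^r$ vanishes on $K'$. By continuity there is an invariant open neighborhood $U$ of $K'$ such that $u^r$ vanishes on $\overline U$.

Choose a smooth invariant function $\chi:S\to[0,1]$ with support in $\{|\tau-j|<1/4\}$ which is $0$ on an open neighborhood $U_0$ of $K'$ and $1$ near $K_j\setminus U$. Let $f=\tau+\varepsilon\chi$ with $0<\varepsilon<1/4$. Its sublevel sets at $j-\frac12$ and $j+\frac12$ are $X_{j-1}$ and $X_j$. We only consider critical points of $f$ between these two levels. They converge to $K_j$ as $\varepsilon\to0$. For small $\varepsilon$ we therefore have:
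\begin{itemize}
\item[(i)] \emph{The critical points with value $j$ lie in $U$.} Indeed, a critical point outside $U$ is close to $K_j\setminus U$, where $\chi$ is identically $1$. So it belongs to $K_j$ and has value $j+\varepsilon$.
\item[(ii)] \emph{The critical points with value different from $j$ have Morse index greater than $l+2r$.} Indeed, critical points in $U_0$ have value $j$. The others are close to the compact set $K_j\setminus U_0$, and the Morse index is lower semicontinuous.
\end{itemize}

By (i) and the equivariant deformation lemma (cf.\ \cite{FR}, \cite[App.~A]{Rb}) there are $\delta_0\in(0,1/2)$ and an equivariant deformation, along which $f$ does not increase, whose final map $h$ sends $\{f\le j+\delta_0\}\setminus U$ into $\{f\le j-\delta_0\}$. The function $f$ is smooth near its critical points. By Sard's theorem we can choose $\delta\in(0,\delta_0)$ such that $j\pm\delta$ are regular values. With $Y_\pm=\{f\le j\pm\delta\}$ we have
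\[
X_{j-1}\subset Y_-\subset Y_+\subset X_j .
\]

The class $u^r$ annihilates $H^*_{S^1}(Y_+,Y_-)$. To see this, write $Y_+$ as the union of the compact sets $Y'=Y_+\cap h^{-1}(Y_-)\supset Y_-$ and $Y''=Y_+\cap\overline U$. Every class of $(Y_+,Y_-)$ lifts to $(Y_+,Y')$ by means of $h^*$, and $u^r$ lifts to $(Y_+,Y'')$. The product of the two lifts lies in $H^*_{S^1}(Y_+,Y_+)=0$.

Next we approximate $f$ near its critical set, in the $C^2$ topology and without regard to the group action, by a Morse function. By (ii), the ordinary cohomology of the pairs $(Y_-,X_{j-1})$ and $(X_j,Y_+)$ vanishes in degrees $\le l+2r$. The Gysin sequence gives the same vanishing for their equivariant cohomology.

Since $H^l_{S^1}(Y_-,X_{j-1})=0$, the class $\eta$ lifts to some $\eta'\in H^l_{S^1}(X_j,Y_-)$. The class $u^r\eta'$ restricts to zero on $(Y_+,Y_-)$, so it comes from $H^{l+2r}_{S^1}(X_j,Y_+)=0$. Thus $u^r\eta'=0$, and $u^r\eta=0$.
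\end{proof}

\section{The average index and the nullity}

Bott's iteration formula \cite{Bo}, in its version for symplectic paths \cite[Ch.~9]{Lo}, expresses $\ind(c^j)$ as the sum over the $j$-th roots of unity of a step function on the unit circle. The mean value of this function is the \emph{average index}
\[
\alpha_c=\lim_{j\to\infty}\frac{\ind(c^j)}{j}.
\]
We use the following consequence, the iteration inequalities of Liu and Long \cite[Thm.~10.1.2]{Lo}: for all $j\ge1$,
\begin{equation}\label{eq:iteration}
j\alpha_c-n\le\ind(c^j)\le j\alpha_c+n-\nulli(c^j).
\end{equation}

The index and the average index are defined for every path $\gamma$ in ${\rm Sp}(2d)$ starting at the identity. Both are invariant under conjugation and under homotopies with fixed endpoints, and both are additive under direct sums. The average index depends continuously on $\gamma$. The constant path has index $-d$ and average index $0$. If $d\ge1$ and $1$ is not an eigenvalue of the endpoint of $\gamma$, then by \cite[Sec.~3]{SZ}
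\begin{equation}\label{eq:strict}
|\ind(\gamma)-\alpha_\gamma|<d .
\end{equation}

\begin{lem}\label{lem:nullity}
If $\ind(c)\ge n$, then $\alpha_c\ge\nulli(c)$. The inequality is strict if $F_c$ is a symplectic subspace different from $\R^{2n}$.
\end{lem}

\begin{proof}
The first statement is \eqref{eq:iteration} for $j=1$. Now let $F_c$ be symplectic of dimension $2m<2n$. Its $\omega$-orthogonal complement $G$ is invariant under $P_c$ and contains no non-zero fixed vector. Since $G\ne0$, the inclusion ${\rm Sp}(G)\subset{\rm Sp}(2n)$ is onto on fundamental groups. So the linearized flow is homotopic, with fixed endpoints, to the direct sum of the constant path on $F_c$ and a path $\gamma$ on $G$. Then $\alpha_\gamma=\alpha_c$, and \eqref{eq:strict} yields
\[
n\le\ind(c)=-m+\ind(\gamma)<\alpha_c+n-2m .\qedhere
\]
\end{proof}

The function $[x]\mapsto\alpha_{c_x}$ is continuous on $B$. Hence the sets
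\[
B(a)=\{[x]\in B\,;\ \alpha_{c_x}\le a\}
\]
are compact. The next Proposition is the only place where dynamical convexity enters. The passage to a minimal compact carrier of a cohomology class is a classical device of dimension theory.

\begin{pro}\label{pro:euler}
Let $\Sigma$ be dynamically convex and not Zoll. Then for every integer $m\ge1$ the class $e^{m-1}$ vanishes on $B(2m)$.
\end{pro}

\begin{proof}
Assume that $e^{m-1}$ does not vanish on $B(2m)$, and put $d=2m-2$. By continuity of the cohomology and Zorn's lemma there is a compact set $Z\subset B(2m)$ which is minimal with the property $e^{m-1}|_Z\ne0$. Let $\widetilde Z\subset K$ be its preimage. We show first that $\widetilde Z$ is a smooth manifold.

Let $x\in\widetilde Z$, and let $\Delta\subset\Sigma$ be a small disc through $x$ with tangent space $\xi_x$. Since $x$ has minimal period $1$, the projection $K\cap\Delta\to B$ is a homeomorphism onto an open neighborhood of $[x]$. The points of $K\cap\Delta$ near $x$ are fixed points of the Poincar\'e map $\psi$ of $\Delta$. In local coordinates the differential of $\psi-{\rm id}$ at $x$ has kernel $F'_{c_x}$. Choose a maximal set of components of $\psi-{\rm id}$ whose differentials at $x$ are independent. Near $x$ their common zero set is a smooth submanifold $M_x\subset\Delta$ which contains $K\cap\Delta$ and has tangent space $T_xM_x=F'_{c_x}$. By \eqref{eq:F} and Lemma~\ref{lem:nullity},
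\[
\dim M_x=\nulli(c_x)-2\le\alpha_{c_x}-2\le d .
\]

Let $O\subset M_x$ be a small open ball around $x$. The set $C=\widetilde Z\cap O$ is closed in $O$, and we identify it with an open neighborhood of $[x]$ in $Z$. By minimality $e^{m-1}$ vanishes on $Z\setminus C$. The exact sequence
\[
H^d_c(C)\longrightarrow H^d(Z)\longrightarrow H^d(Z\setminus C),
\]
where $H_c^*$ denotes cohomology with compact supports, shows that $H^d_c(C)\ne0$. Since $\dim O\le d$, we also have the exact sequence
\[
H^d_c(O\setminus C)\longrightarrow H^d_c(O)\longrightarrow H^d_c(C)\longrightarrow0 .
\]
If $\dim O<d$, then the middle group is zero. If $\dim O=d$ and $O\setminus C\ne\emptyset$, then the first map is onto. Neither is possible, so $\dim O=d$ and $C=O$.

Thus near each of its points $\widetilde Z$ is obtained by flowing out $M_x$. It is a closed smooth submanifold of $\Sigma$ of dimension $2m-1$ with
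\[
T_x\widetilde Z=\R R(x)\oplus F'_{c_x}.
\]
In particular $m\le n$. If $m=n$, then $\widetilde Z$ is open and closed in the connected manifold $\Sigma$, and $\Sigma$ is Zoll. So $m<n$.

The form $\lambda$ is a connection form for the smooth circle bundle $\widetilde Z\to Z$. Hence $\omega=d\lambda$ descends to a $2$-form on $Z$ which represents $\pm e$. Since $e^{m-1}\ne0$ on $Z$, there is a point $x\in\widetilde Z$ at which $\omega^{m-1}$ is non-zero on the $(2m-2)$-dimensional space $F'_{c_x}$. (For $m=1$ any point will do.) By \eqref{eq:F}, the space $F_{c_x}$ is then symplectic of dimension $2m<2n$. Lemma~\ref{lem:nullity} gives $\alpha_{c_x}>2m$, which contradicts $Z\subset B(2m)$.
\end{proof}

\section{Proof of the Theorem}

\begin{proof}
Suppose that $\Sigma$ is dynamically convex, that all prime closed characteristics have action $1$, and that $\Sigma$ is not Zoll. Choose an integer $m_0\ge1$ with $B(2m_0)=B$. The set $B(2m)$ is the intersection of the sets $B(2m+\varepsilon)$, $\varepsilon>0$. By Proposition~\ref{pro:euler} and continuity there is $\varepsilon>0$ such that
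\begin{equation}\label{eq:eps}
e^{m-1}=0\ \text{ on }B(2m+\varepsilon)\qquad\text{for }m=1,\dots,m_0 .
\end{equation}

We claim that for each $m=m_0,m_0-1,\dots,0$ there is a constant $C_m\ge0$, \emph{independent of $T$ and $N$}, such that
\begin{equation}\label{eq:claim}
k_j\le mj+C_m\qquad\text{whenever }0\le j<T-\tfrac12 .
\end{equation}
For $m=m_0$ we apply Proposition~\ref{pro:jump} with $B'=B$ and $r=m_0-1$. Condition \eqref{eq:large} is empty in this case. Since $k_0=0$, the claim holds with $C_{m_0}=0$.

Assume \eqref{eq:claim} for some $m\ge1$, and choose an integer $j_m\ge(2C_m+2n)/\varepsilon$. Let $j_m\le j<T-\frac12$. For $[x]\notin B(2m+\varepsilon)$ we obtain from \eqref{eq:iteration} and \eqref{eq:claim}
\[
\ind(c_x^j)>(2m+\varepsilon)j-n\ge 2mj+2C_m+n>2k_{j-1}+2(m-1)+n .
\]
By \eqref{eq:eps} we can apply Proposition~\ref{pro:jump} with $B'=B(2m+\varepsilon)$ and $r=m-1$. Hence
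\[
k_j\le k_{j-1}+m-1\qquad\text{for }j\ge j_m .
\]
For $j\le j_m$ the bound \eqref{eq:claim} gives $k_j\le(m-1)j+C_m+j_m$. Together these two estimates prove the claim for $m-1$, with $C_{m-1}=C_m+j_m$.

For $m=0$ we arrive at $k_j\le C_0$. Now choose $j$ with $n\lfloor b_1j/\pi\rfloor>C_0$, and then $T>j+\frac12$. Lemma~\ref{lem:growth} gives $k_j>C_0$, a contradiction.
\end{proof}

\begin{rem}
The number two in the Theorem is optimal in every dimension. For $0<p<n$ and irrational $b>0$ the ellipsoid
\[
\pi\sum_{k\le p}|z_k|^2+\frac{\pi}{b}\sum_{k>p}|z_k|^2=1
\]
is not Zoll, and its prime closed characteristics have the actions $1$ and $b$ only.

Two stronger statements are not proved here. The first is the full analogue of \cite{CM}, in which the closed orbits are only assumed to have a common period. Families of different minimal periods could then share the new classes, and our counting argument gives no contradiction. The second is the Theorem without an index condition. It would give a second closed characteristic on every star-shaped hypersurface, which to our knowledge is open for $n\ge3$, cf.\ \cite{CGG1}. For an arbitrary star-shaped hypersurface with a single prime action, our proof shows that it is Zoll or carries a prime closed characteristic of index less than $n$.
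\end{rem}

\end{document}
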